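\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{a4wide,amssymb}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[Global control of compressible Navier--Stokes]{Global exact controllability of the three-dimensional compressible Navier--Stokes equations on the torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Compressible Navier--Stokes equations; Exact controllability; Moving control; Unique continuation property; Return method}

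\begin{abstract}
We study the barotropic compressible Navier--Stokes equations on the three-dimensional torus, driven by a force supported in a fixed and arbitrarily small open set. We prove that every smooth initial state with positive density, whatever its size, can be brought exactly to rest in finite time along a strong solution. The system linearized at rest is not null controllable, since its spectrum has a finite accumulation point. The proof makes the fixed control act as a moving one, first through a nearly empty region carried by the fluid, and then through a uniform current.
\end{abstract}

\maketitle

\section{Introduction}

The motion of a viscous barotropic gas on the torus $\T^3=(\R/2\pi\Z)^3$ is governed by the compressible Navier--Stokes equations
\begin{equation}\label{NS}
\rho_t+\dv(\rho u)=0,\qquad \rho(u_t+u\cdot\nabla u)-Lu+\nabla p(\rho)=f .
\end{equation}
Here $\rho$ is the density, $u$ is the velocity, and $Lu=\mu\Delta u+(\nu-\mu)\nabla\dv u$ with constant viscosities $\mu,\nu>0$. The pressure $p\in C^1([0,\infty))\cap C^\infty((0,\infty))$ is nonnegative, with $p'>0$ on $(0,\infty)$. This covers $p(\rho)=\rho^\gamma$ for every $\gamma\ge1$. The force $f$ is the control, and it must be supported in a given nonempty open set $\omega\subset\T^3$. No mass is added or removed. We ask whether such a force can bring an arbitrary flow exactly to rest.

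For incompressible fluids without boundary, global results of this kind go back to Coron and Fursikov \cite{CF} and to Fursikov and Imanuvilov \cite{FI}. For \eqref{NS}, the closest result is that of Ervedoza, Glass and Guerrero \cite{EGG}, which extends the one-dimensional theorem of \cite{EGGP}. It gives the \emph{local} exact controllability to a constant state with \emph{nonzero} velocity, with controls on the \emph{whole} boundary of a domain. Local boundary controllability has also been obtained for nonconstant targets in dimension one \cite{ES}, for heat-conducting gases \cite{Molina}, and for compressible magnetohydrodynamics \cite{Tao}.

Two questions are left open by these works, and both are pointed out in \cite{KSV}. The first is whether the rest state can be reached. The system linearized at rest is not null controllable by a localized force \cite{CRR,Maity,BKL}, so that any proof must use the nonlinearity. The second is whether large data can be controlled. In dimension three one cannot wait for the flow to settle, since smooth solutions are in general only available for a short time.

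Our starting point is the work of Rosier and Zhang \cite{RZ} on the Benjamin--Bona--Mahony equation. There, as here, exact controllability is obstructed by an accumulation point in the spectrum. They showed that the obstruction disappears when the support of the control sweeps the domain, the equation splitting in the moving frame into an elliptic equation and a transport equation. They then reached large data by combining local controllability with exponential stability. Moving controls were applied to linear viscoelasticity in \cite{MRR,CRZ}.

In our problem $\omega$ does not move, and we imitate a moving control in two ways.
\begin{enumerate}
\item[(i)] Where the density vanishes, the momentum equation is elliptic. By unique continuation, a force applied in a connected vacuum region meeting $\omega$ can be replaced, up to a small error, by a force applied in $\omega$. We make an almost empty hole in $\omega$ and let a tiny moving source draw it into a filament that passes near every point. Once slightly inflated, the filament exerts any prescribed body force. This gives a global approximate controllability result with a fixed bound on the density.
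\item[(ii)] In a uniform current with an irrational direction, the fluid particles see $\omega$ as a region that sweeps the torus. We use this, in the spirit of Coron's return method \cite{Coron}, to prepare the density so that the current can afterwards be stopped exactly.
\end{enumerate}
An exponential stability result connects (i) to (ii). The outcome is the following theorem, which answers both questions on $\T^3$.

\begin{theorem}\label{main}
Let $\omega\subset\T^3$ be a nonempty open set. Let $(\rho_0,u_0)\in C^\infty(\T^3)$ with $\rho_0>0$, and let $m$ be the mean value of $\rho_0$. Then there exist a time $T>0$ and a control $f\in L^2(0,T;H^1(\T^3))$, supported in $[0,T]\times\omega$, such that \eqref{NS} has a unique solution
\begin{equation}\label{class}
0<\rho\in C([0,T];H^2(\T^3)),\qquad u\in C([0,T];H^2(\T^3))\cap L^2(0,T;H^3(\T^3))
\end{equation}
with initial data $(\rho_0,u_0)$, and this solution satisfies
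\[
\rho(T,x)=m,\qquad u(T,x)=0,\qquad x\in\T^3 .
\]
\end{theorem}

The time $T$ depends on the data, and we do not claim that it can be taken small. The dimension matters in (i), where the moving source has to be small in $H^1$.

Section \ref{sec2} collects a priori estimates that do not involve a lower bound on the density. Section \ref{sec3} carries out (i). Section \ref{sec4} contains (ii), the stability result, and the proof of Theorem \ref{main}.

\section{Wellposedness and a priori estimates}\label{sec2}

After a change of units, all densities have mean value $1$. We fix a ball $B(x_0,4r)\subset\omega$ and set $\omega_0=B(x_0,r)$. We write $\|\cdot\|_q$ for the norm of $L^q(\T^3)$, $L^qX$ for Lebesgue spaces in time with values in $X$, $\partial$ for space-time derivatives, and $\dot\varphi=D_t\varphi=\varphi_t+u\cdot\nabla\varphi$. The operators $\Delta^{-1}$ and $L^{-1}$ vanish on constants. A \emph{smooth solution} is a $C^\infty$ solution with $\rho>0$. We put
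\begin{gather*}
\cN(\rho,u)=\|\rho\|_{L^\infty W^{1,4}}+\|u\|_{L^\infty W^{1,6}}+\|u\|_{L^2W^{2,4}}+\|u_t\|_{L^2L^4},\\
\|g\|_{\cF}=\|g\|_{L^\infty L^4}+\|g_t\|_{L^2H^{-1}} .
\end{gather*}
If $0\le\rho\le R$, Poincar\'e's inequality gives $\|z\|_{H^1}\le C_R(\|\nabla z\|_2+|\int\rho z|)$. We also need the classical logarithmic inequality (see \cite{BKM})
\begin{equation}\label{log}
\|\nabla^2\Delta^{-1}\varphi\|_\infty\le C\|\varphi\|_\infty\log\big(2+\|\nabla\varphi\|_4/\|\varphi\|_\infty\big).
\end{equation}

Some of our auxiliary forces are attached to the fluid particles. We therefore consider
\begin{equation}\label{aux}
\begin{gathered}
\rho\dot u-Lu+\nabla p(\rho)=g+\sigma b-\nabla q-Lv,\qquad q=Q(t,s),\\
\rho_t+\dv(\rho u)=0,\qquad \sigma_t+\dv(\sigma u)=0,\qquad \dot s=0 ,
\end{gathered}
\end{equation}
where the vector fields $g,b,v$ and the function $Q$ are smooth and given. For $b=v=0$ and $Q=0$ this is \eqref{NS}. System \eqref{aux} is hyperbolic-parabolic. Hence smooth data with $\rho>0$ have a unique local smooth solution, which continues as long as $1/\rho$ and the Sobolev norms stay bounded \cite{VH}. The next lemma uses the argument behind the usual continuation criteria \cite{SWZ}.

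\begin{lemma}\label{cont}
Let a smooth solution of \eqref{aux} on $[0,T)$ satisfy, with $\Xi=(\rho,\sigma,s)$,
\[
\|\Xi(0)\|_{W^{1,4}}+\|\Xi\|_{L^\infty L^\infty}+\|u\|_{L^\infty W^{1,6}}+\|\dot u\|_{L^2L^4}+\|g\|_{L^\infty L^4}\le R .
\]
Then $\cN(\rho,u)+\|\Xi\|_{L^\infty W^{1,4}}\le C(R,T,b,v,Q)$, and the solution extends smoothly beyond $T$.
\end{lemma}

\begin{proof}
Let $P=p(\rho)+q$ and $G=\rho\dot u-g-\sigma b+Lv$. The momentum equation gives
\begin{equation}\label{ell}
\Delta(\nu\dv u-P)=\dv G,\qquad \mu\Delta\curl u=\curl G .
\end{equation}
Thus $k=1+\|\nu\dv u-P\|_{W^{1,4}}+\|\curl u\|_{W^{1,4}}$ is bounded in $L^2(0,T)$. With $y=2+\|\nabla\Xi\|_4$ we have $\|\nabla^2u\|_4\le C(k+y)$ and, by \eqref{log}, $\|\nabla u\|_\infty\le C(k+\log y)$. The transport equations give
\[
y'\le C(\|\nabla u\|_\infty y+\|\nabla^2u\|_4)\le C(k+\log y)y ,
\]
and the bound follows. In particular $\nabla u\in L^2L^\infty$, so that $1/\rho$ is bounded. In the $H^j$ energy estimate, the commutators are bounded by $C(\|\nabla u\|_\infty\|(\Xi,u)\|_{H^j}+\|\nabla\Xi\|_4\|u\|_{W^{j,4}})$. Interpolating the last norm between $H^j$ and $H^{j+1}$ and using the viscosity, we get
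\[
\frac d{dt}\|(\Xi,u)\|_{H^j}^2\le C_j(1+\|\nabla u\|_\infty^2)(1+\|(\Xi,u)\|_{H^j}^2),
\]
where $C_j$ may depend on $\inf\rho$. So all Sobolev norms stay bounded.
\end{proof}

We now recall Hoff's estimate \cite{Hoff}. The field $w=u-v$ solves
\begin{equation}\label{weq}
\rho\dot w-Lw+\nabla P=g+\sigma b-\rho\dot v .
\end{equation}
The operator $\mathcal D\varphi=\varphi_t+\dv(\varphi u)$ satisfies $\mathcal D(\rho\varphi)=\rho\dot\varphi$, $\mathcal D(\sigma\varphi)=\sigma\dot\varphi$ and $\mathcal D\partial_k\varphi=\partial_k\mathcal D\varphi-\dv(\varphi\,\partial_ku)$. We apply it to each component of \eqref{weq} and multiply by $\dot w$. If $\rho\le R$, we find for $Y=\int\rho|\dot w|^2$ that
\begin{equation}\label{hoff}
Y'+c\|\dot w\|_{H^1}^2\le C\Big(Y+\big\||\nabla u|(1+|\nabla w|+|q|)\big\|_2^2+\|\dot q\|_2^2+\|\mathcal Dg+\sigma\dot b\|_{H^{-1}}^2+\|\ddot v\|_{6/5}^2\Big),
\end{equation}
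where $c,C>0$ depend on $R$. Finally we define $\Phi$ by
\begin{equation}\label{flux}
-\nu D_t\log\rho=\nu\dv u=\nu\dv v+\Delta^{-1}\dv(\rho\dot v)+p(\rho)+q+\Phi .
\end{equation}

\begin{proposition}\label{stab}
Let $T$, $R$ and $b$ be given. There is $C>0$, and for each $\eta\in(0,1)$ there is $\delta>0$, with the following property. Let $(\bar\rho,\bar u)$ be smooth on $[0,T]$, with $\bar\rho>0$, $\cN(\bar\rho,\bar u)\le R$ and
\begin{equation}\label{ref}
\begin{gathered}
\bar\rho_t+\dv(\bar\rho\bar u)=r_1,\qquad
\bar\rho(\bar u_t+\bar u\cdot\nabla\bar u)-L\bar u+\nabla p(\bar\rho)=g+\bar\rho b+r_2,\\
\|g\|_{\cF}\le R,\qquad \|r_1\|_{L^2L^2}+\|r_2\|_{L^2H^{-1}}\le\delta .
\end{gathered}
\end{equation}
Consider a smooth solution of \eqref{aux} on $[0,T')\subset[0,T]$ with $(\rho,w)(0)=(\bar\rho,\bar u)(0)$, $Y(0)\le R$ and $\rho\le R$. Assume that
\begin{gather}
\|v\|_{L^\infty L^{60}}+\|\partial v\|_{L^\infty L^{5/2}}+\|\partial^2v\|_{L^2L^{5/4}}\le\delta,\label{Hv}\\
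\|q\|_{L^\infty L^{10}}+\|\dot q\|_{L^2L^2}\le\delta,\label{Hq}\\
\|\sigma-\rho\|_{W^{-1,10}}+\|\nabla\Delta^{-1}((\sigma-\rho)b)\|_\infty\le\delta\quad\text{on the time support of } b.\label{Hs}
\end{gather}
Then, with $\bar\Phi=\nu\dv\bar u-p(\bar\rho)$, we have on $[0,T')$
\begin{gather*}
\|w\|_{L^\infty W^{1,6}}+\|\dot w\|_{L^2H^1}\le C,\\
\|\rho-\bar\rho\|_{L^\infty L^2}+\|w-\bar u\|_{L^2H^1}+\|w-\bar u\|_{L^\infty L^\infty}+\|\Phi-\bar\Phi\|_{L^1L^\infty}\le\eta .
\end{gather*}
\end{proposition}

\begin{proof}
Let $z=w-\bar u$, $\varrho=\rho-\bar\rho$ and $\bar a=\bar u_t+\bar u\cdot\nabla\bar u$. By continuity we may assume that $\|z\|_\infty\le1$. Then $\|u\|_{60}\le C$, and H\"older's inequality gives
\[
\|\dot v\|_{12/5}\le C\delta,\qquad \|\ddot v\|_{6/5}\le C\|\partial^2v\|_{5/4}+C\delta(1+\|\dot w\|_{H^1}).
\]
The differences solve
\begin{gather*}
\varrho_t+\dv(\varrho u)+\dv(\bar\rho(z+v))=-r_1,\\
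\rho\dot z-Lz=-\nabla(p(\rho)-p(\bar\rho)+q)+(\sigma-\rho)b+\varrho(b-\bar a)-\rho\dot v-\rho(z+v)\cdot\nabla\bar u-r_2 .
\end{gather*}
We multiply by $\varrho$ and $z$. Since $\varrho$ is bounded, $|\int\varrho^2\dv u|\le\|\dv\bar u\|_\infty\|\varrho\|_2^2+C\|\varrho\|_2\|z+v\|_{H^1}$. Thus $E=\int(\varrho^2+\rho|z|^2)$ satisfies
\begin{equation}\label{L2}
E'+c\|z\|_{H^1}^2\le C(1+\|\nabla\bar u\|_\infty+\|\bar a\|_3^2+\|\nabla\bar\rho\|_3^2)E+C(\delta^2+\|r_1\|_2^2+\|r_2\|_{H^{-1}}^2),
\end{equation}
whence $\|\varrho\|_{L^\infty L^2}+\|z\|_{L^2H^1}\le C\delta$.

Let $Z=1+Y$. Elliptic regularity in \eqref{weq} yields $\|\nabla w\|_6\le CZ^{1/2}$ and $\|\nabla w\|_{10}\le C(1+\|\dot w\|_{H^1})$. Therefore
\[
\|\nabla w\|_4^4\le C+C\|\nabla z\|_2Z^{3/2},\qquad \big\||\nabla v|(1+|\nabla w|+|q|)\big\|_2\le C\delta(1+\|\dot w\|_{H^1}).
\]
Moreover $\|\mathcal Dg\|_{H^{-1}}\le\|g_t\|_{H^{-1}}+C$, and $\|\sigma\dot b\|_{H^{-1}}\le C(1+\|u\|_{H^1})$ by \eqref{Hs}. For $\delta$ small, \eqref{hoff} becomes
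\[
Z'+c\|\dot w\|_{H^1}^2\le C(1+\|\nabla z\|_2Z^{1/2})Z+k(t),\qquad \|k\|_{L^1}\le C .
\]
As long as $\int_0^t\|\nabla z\|_2Z^{1/2}\le1$, Gronwall's lemma bounds $Z$, so that this integral is in fact $O(\delta)$. This proves the first estimate.

It follows that $z$ is bounded in $L^\infty W^{1,6}\cap H^1L^2$. As it is $O(\delta)$ in $L^2L^2$, it is small in $L^\infty L^\infty$. Finally $\Delta\Phi=\dv(\rho\dot w-g-\sigma b)$. Hence $\Phi-\bar\Phi+\Delta^{-1}\dv((\sigma-\rho)b)$ is bounded in $L^2W^{1,4}$. It is $O(\delta)$ in $L^2L^2$ by \eqref{flux}, and so it is small in $L^2L^\infty$. We conclude with \eqref{Hs}.
\end{proof}

Estimate \eqref{L2} with $\delta=0$ also proves uniqueness in the class \eqref{class}.

\begin{corollary}\label{cor}
Let $T,R,\eta>0$. There is $\delta>0$ with the following property. Let $(\bar\rho,\bar u)$ and $g$ be as in Proposition \ref{stab}, with $b=0$. Let $(\rho,u)$ be the smooth solution of \eqref{NS} with $f=g$ and data $(\bar\rho,\bar u)(0)$, and assume that $Y(0)\le R$. Then $(\rho,u)$ exists on $[0,T]$, $\cN(\rho,u)\le C(T,R)$, and
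\[
\|(\rho-\bar\rho,u-\bar u)\|_{L^\infty L^\infty}+\|u-\bar u\|_{L^2H^1}\le\eta .
\]
\end{corollary}

\begin{proof}
Choose $R'\ge R$, depending only on $T,R$, with $R'\ge2\|\bar\rho(0)\|_\infty\exp((1+\|\bar\Phi\|_{L^1L^\infty})/\nu)$. As long as $\rho\le R'$, Proposition \ref{stab} and \eqref{flux} give $\rho\le R'/2$. So Lemma \ref{cont} applies up to time $T$. The densities are close in $L^\infty L^2$ and bounded in $L^\infty W^{1,4}$, hence uniformly close.
\end{proof}

\section{Unique continuation and approximate controllability}\label{sec3}

This section is devoted to the following result. It is essential that $\rho^*$ does not depend on $\eta$.

\begin{theorem}\label{approx}
Let $(\rho_0,u_0)$ be smooth with $\rho_0>0$, and let $u_*\in\R^3$. There is $\rho^*>0$ such that, for every $\eta>0$, a force supported in $\omega$ steers $(\rho_0,u_0)$ to a smooth state $(\rho_1,u_1)$ with
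\[
0<\rho_1\le\rho^*,\qquad \|\rho_1-1\|_2+\|u_1-u_*\|_{H^1}\le\eta .
\]
The force and the solution are smooth on each of finitely many consecutive closed time intervals.
\end{theorem}

\subsection{Three lemmas}
The first one says that the state can be changed at will inside $\omega$.

\begin{lemma}\label{surgery}
Let $(\rho,u)$ be a smooth solution of \eqref{NS} on $[t_0,t_1]$, with $f$ supported in $\omega$. Let $(\rho_1,u_1)$ be a smooth state with $\rho_1>0$ and the same mass, equal to $(\rho,u)(t_1)$ outside $B(x_0,2r)$. Then a smooth force supported in $\omega$ steers $(\rho,u)(t_0)$ to $(\rho_1,u_1)$ along a smooth solution.
\end{lemma}

\begin{proof}
Write $\rho(t_1)-\rho_1=\dv Z$ with $Z\in C_c^\infty(B(x_0,3r))$. Let $\theta\in C_c^\infty(\R;[0,1])$ equal $1$ near $0$, and set
\[
\zeta=\theta\big((t-t_1)/\eps\big)\big[Z+(t-t_1)(\rho_1u_1-(\rho u)(t_1))\big],\qquad \tilde\rho=\rho-\dv\zeta,\qquad \tilde\rho\tilde u=\rho u+\zeta_t .
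\]
Then $\tilde\rho=(1-\theta)\rho(t_1)+\theta\rho_1+O(\eps)$ on the support of $\zeta$, so $\tilde\rho>0$ for small $\eps$. The continuity equation holds, and the momentum equation defines the force.
\end{proof}

The second one is the classical duality between unique continuation and approximation \cite{Lax}.

\begin{lemma}\label{runge}
Let $O\subset\T^3$ be a connected open set meeting $\omega$. The fields $LW+f$, with $W\in C_c^\infty(O)$ and $f\in C_c^\infty(O\cap\omega)$, are dense in $L^4(O)$.
\end{lemma}

\begin{proof}
If $\varphi\in L^{4/3}(O)$ annihilates them, then $L\varphi=0$ in $O$ and $\varphi=0$ in $O\cap\omega$. As $L$ is elliptic with constant coefficients, $\varphi$ is analytic. Hence $\varphi=0$.
\end{proof}

The third one describes the moving source. Let $n$ be a unit vector, and let $\chi\in C_c^\infty(B(0,1/4))$ be radial with integral $1$. For $\varkappa\in[0,1]$, let $V=V_0+\varkappa V_1$ be the decaying solution in $\R^3$ of
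\[
LV=\dv(S\chi),\qquad S=4\pi\nu(I-\varkappa\,n\otimes n).
\]
Then $|\nabla^jV_i(y)|\le C_j(1+|y|)^{-2-j}$. For $|y|\ge1/4$ we have $V_0=y/|y|^3$ and $\dv V_1=\partial_n^2|y|^{-1}$. The field $V_0-n$ is Rankine's flow past a half-body. Particles linger near its stagnation point $y=n$, where inertia could compress them without bound. The term $V_1$ prevents this.

\begin{lemma}\label{source}
Let $\Psi=\arctan\phi$, where $\phi(y)=-|y|^{-1}-n\cdot y$. There are $\varkappa_0,c_0>0$, depending only on $\mu,\nu$, such that for $0<\beta\le1$, $\varkappa=\beta\varkappa_0$ and $|\xi|\le\varkappa_0$:
\begin{enumerate}
\item[(a)] $(V+\xi-n)\cdot y>0$ for $|y|=1/2$;
\item[(b)] $(V+\xi-n)\cdot\nabla\Psi\ge0$ for $|y|\ge2$;
\item[(c)] $\beta(V+\xi-n)\cdot\nabla\Psi+\dv V\ge c_0\beta|y|^{-2}$ for $|y|\ge1/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $|y|\ge1/2$ we have $V+\xi-n=\nabla\phi+O(\varkappa_0)$, and $\nabla\phi=y/|y|^3-n$ vanishes only at $y=n$. This gives (a) and (b). The left side of (c), divided by $\beta$, is at least
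\[
\frac{|\nabla\phi|^2-C\varkappa_0|\nabla\phi|}{1+\phi^2}+\varkappa_0\dv V_1 .
\]
As $\dv V_1(n)=2$, this is at least $\varkappa_0-C\varkappa_0^2$ on a fixed ball around $n$. Outside that ball $|\nabla\phi|\ge c$, and the expression is at least $c|y|^{-2}-C\varkappa_0|y|^{-3}$. It remains to take $\varkappa_0$ small.
\end{proof}

\subsection{Proof of Theorem \ref{approx}}
We first use forces supported in $\omega$ and in an almost empty region that moves with the fluid (Steps 1--3). We then move them all into $\omega$ (Step 4).

\medskip\noindent
{\sc Step 1. A reference trajectory with a hole.}
Let $(\rho^f,u^f)$ be the uncontrolled smooth solution. Shifting time, we let it start at $t=-T$ and exist on $[-T,T]$, with $T$ small. Let $\theta_1,\theta_2$ be smooth functions that increase from $0$ to $1$, on $[T/3,T/2]$ and $[T/2,2T/3]$ respectively. The pair defined by
\[
\tilde\rho=(1-\theta_2)\rho^f+\theta_2,\qquad \tilde\rho\tilde u=(1-\theta_2)\rho^fu^f+\theta_2'\nabla\Delta^{-1}(\rho^f-1)
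\]
solves the continuity equation. Let $\tilde x(t)\in\R^3$ be its particle path with $\tilde x(0)=x_0$, let $j(t)=\theta_1(t)(x_0+tu_*-\tilde x(t))$, and set
\[
\rho^\flat(t,x)=\tilde\rho(t,x-j(t)),\qquad \bar u(t,x)=\tilde u(t,x-j(t))+j'(t).
\]
This is a smooth solution of \eqref{NS} with a force $\rho^\flat b$, where $b=0$ for $t\notin[T/3,2T/3]$. It equals $(1,u_*)$ for $t\ge2T/3$. Let $\bar X$ be the flow of $\bar u$ from time $0$. If $T$ and then $r_0$ are small, $\bar X(t,B(x_0,2r_0))\subset\omega_0$ for $0\le t\le T$.

Let $G_0=B(x_0,r_0)$. Pick a smooth $\vartheta\ge0$, equal to $0$ on $G_0$ and to $1$ outside $B(x_0,2r_0)$, with $\int\rho^\flat(0)(\vartheta-1)=0$. For $0<\eps<1$ put
\[
\bar\rho=\rho^\flat\,\big(\eps+(1-\eps)\,\vartheta\circ\bar X^{-1}\big).
\]
Then \eqref{ref} holds with $r_1=0$, $r_2=0$ and a smooth $g=g_\eps$ supported in $\overline{\omega_0}$. Both $\cN(\bar\rho,\bar u)$ and $\|g_\eps\|_{\cF}$ are bounded uniformly in $\eps$. By Lemma \ref{surgery}, the state $(\bar\rho,\bar u)(0)$ can be reached from $(\rho_0,u_0)$. All the solutions below start from this state and coincide with $(\bar\rho,\bar u)$ for small $t$, so $Y(0)$ is uniformly bounded. Set
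\[
\rho^*=4\sup_\eps\ \|\bar\rho(0)\|_\infty\exp\big(C_*+(1+\|\bar\Phi\|_{L^1L^\infty})/\nu\big),
\]
where $C_*>0$ depends only on $\mu,\nu$ and comes from Claim 2 below.

Let $\eta$ be small. Let $\delta$ be given by Proposition \ref{stab}, with $R$ larger than $\rho^*$ and the uniform bounds above. We shall choose small parameters $\theta$, $d_0$, $h$, $\tau$, $\ell$, $\eps$, in this order. The first three are fixed in Step 3, by means of constants that do not depend on the last three.

\medskip\noindent
{\sc Step 2. The moving source.}
Let $n$ be a unit vector with rationally independent components. Choose $l\ge1$ such that every point of $\T^3$ is within $h$ of the segment $\Gamma=x_0+[0,l]n$. Choose $h'\le\min(h,r_0/2)$ such that the $3h'$-neighborhood of $\Gamma$ in $\R^3$ projects injectively to $\T^3$. Let $C_0=\|\bar u\|_{L^\infty L^\infty}+2$, and take $\tau\le T/16$ with
\[
C_0\tau<h'/4,\qquad M:=l/\tau\ge C_0/\varkappa_0 .
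\]
The particles lying in $\overline B(x_0,h')$ at time $\tau$ then come from a compact subset of $G_0$. Take $\beta=1/l$ in Lemma \ref{source}, let $\gamma(t)=x_0+M(t-\tau)n$, and define
\[
v(t)=M\ell^2\theta_\ell(t)\,L^{-1}\dv\big(S\chi_\ell(\cdot-\gamma(t))\big),\qquad \chi_\ell=\ell^{-3}\chi(\cdot/\ell).
\]
The cutoff $0\le\theta_\ell\le1$ is supported in $[\tau,2\tau]$. It equals $1$ except on two \emph{switching intervals} of length $c_1\ell/M$ at the ends, and $\theta_\ell^{(j)}=O(\ell^{-j})$. The constant $c_1$ is specified below. In this step, constants in $O(\cdot)$ may depend on everything except $\ell$ and $\eps$.

Near the origin, the kernels of $L^{-1}$ on $\T^3$ and on $\R^3$ differ by a smooth function. So, with $y=(x-\gamma(t))/\ell$,
\[
v=M\theta_\ell V(y)+O(\ell^2)\ \text{ for }|x-\gamma|\le2,\qquad v=O(\ell^2)\ \text{ for }|x-\gamma|\ge h'/4,
\]
and these remainders are $O(\ell^2)$ in every $C^j_x$. With $D=\ell+|x-\gamma|$ we obtain
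\[
v=O(\ell^2D^{-2}),\qquad \partial v=O(\ell D^{-2}),\qquad \partial^2v=O(D^{-2}),
\]
and $\partial^2v=O(\ell^2D^{-4})$ outside the switching intervals. Hence \eqref{Hv} holds for small $\ell$.

We solve \eqref{aux} on $[0,2\tau]$, where $b=0$, with $g=g_\eps$, this $v$, and $Q=0$. Let $X$ be the flow of $u$, and $G(t)=X(t,G_0)$. As long as $\rho\le\rho^*$, Proposition \ref{stab} applies and gives $|w|\le C_0-1$. Thus
\[
u-Mn=M(\theta_\ell V(y)+\xi-n),\qquad|\xi|\le\varkappa_0,\qquad\text{for }|x-\gamma|\le2 .
\]
Moreover $|u-Mn|\le C_1M$ everywhere, with $C_1=C_1(\mu,\nu)$. We take $c_1=1/(4C_1)$.

\smallskip\noindent
{\sc Claim 1.} \emph{A particle lying in $\overline B(\gamma(t),\ell/4)$ at some time $t\in[\tau,2\tau]$ was in $B(x_0,\ell)$ at time $\tau$. Between the switching intervals, the same holds for $\overline B(\gamma(t),\ell/2)$.}

Indeed, by Lemma \ref{source}(a), no particle enters $\overline B(\gamma,\ell/2)$ between the switching intervals. During each of them, a particle moves by at most $\ell/4$ relative to $\gamma$. In particular, $Lv(t)$ is supported in $G(t)$.

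\smallskip\noindent
{\sc Claim 2.} \emph{If $\ell$ and then $\eps$ are small, then for $t\le2\tau$}
\begin{equation}\label{dens}
\log\|\rho(t)\|_\infty\le\log\|\rho(0)\|_\infty+C_*+\nu^{-1}\int_0^t\|\Phi\|_\infty .
\end{equation}

The kernel of $\nabla\Delta^{-1}$ is bounded by $C|x|^{-2}$, so $\Delta^{-1}\dv(\rho\dot v)=O(\ell/D)$. By \eqref{flux}, $\dv u$ is bounded in $L^1L^\infty$ independently of $\eps$. Therefore $\rho\le C_\ell\,\eps$ in $G(t)$, which is enough there.

Now follow a particle outside $G(t)$, and use \eqref{flux} with $p\ge0$. On a switching interval $|\dv v|\le CM/\ell$, so the terms containing $v$ contribute at most $C(\mu,\nu)$ to $\log\rho$. Between these intervals, $|y|\ge1/2$ by Claim 1. Let $\zeta\in C_c^\infty(B(0,2);[0,1])$ equal $1$ on $B(0,1)$, and put $\mathcal L=\log\rho-\beta\zeta(x-\gamma)\Psi(y)$. Where $|x-\gamma|\le1$, Lemma \ref{source}(c) gives
\[
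D_t\mathcal L\le\frac{|\Phi|}\nu-\frac{c_0\beta M}{\ell|y|^2}+O\Big(\frac1{|y|}\Big)+O(\ell^2)\le\frac{|\Phi|}\nu+O(\ell).
\]
Elsewhere, Lemma \ref{source}(b) gives $D_t\mathcal L\le|\Phi|/\nu+C\beta M+O(\ell)$, with $C=C(\mu,\nu)$. Since $\beta M\tau=1$ and $|\beta\Psi|\le\pi/2$, the claim follows.

\smallskip
Thus $\rho\le\rho^*/4$. By Lemma \ref{cont}, the solution exists on $[0,2\tau]$, with $\cN(\rho,u)$ bounded uniformly in $\eps$.

\smallskip\noindent
{\sc Claim 3.} \emph{Let $\mathcal C$ be the set occupied at time $2\tau$ by the particles lying in $\overline B(x_0,h')$ at time $\tau$. Every point of $\T^3$ is within $3h$ of $\mathcal C$.}

At distance at least $h'/4$ from $\Gamma$ we have $|u|\le C_0$, and $C_0\tau<h'/4$. So $\mathcal C$ lies in the $2h'$-neighborhood of $\Gamma$, and the particle starting from $x_0-h'n/2$ moves by less than $h'/4$. We call this particle the \emph{anchor}. The connected set $\mathcal C$ contains the anchor and, by Claim 1, the point $\gamma(2\tau)$. Its orthogonal projection on the axis therefore covers $\Gamma$, which proves the claim.

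\smallskip
The flows and their inverses are Lipschitz in $(t,x)$, uniformly in $\eps$. We restrict $\eps$ to a sequence tending to $0$ along which they converge uniformly. We denote the limit flow by $X^0$, and put $G^0(t)=X^0(t,G_0)$.

\medskip\noindent
{\sc Step 3. Inflation and distributed forcing.}
Divide $\T^3$ into cubes $K_i$ of side at most $h$. By Claim 3 there are smooth probability densities $\beta_i$, independent of $\eps$, compactly supported in $G^0(2\tau)$ and within $4h$ of $K_i$. Set
\[
\sigma_1=\sum_i\beta_i\int_{K_i}\rho(2\tau),\qquad a=\theta a_0^{10},\qquad Q(t,s)=\frac{\nu a'(t)s}{1+a(t)s},
\]
where $a_0$ increases smoothly from $0$ to $1$ on $[T/8,T/4]$. We continue the solution of \eqref{aux} for $t\ge2\tau$, where $v=0$, with $\sigma=s=\sigma_1$ at $t=2\tau$. The functions $\sigma,s$ play no role at earlier times.

Let $\tilde X$ be the flow from time $2\tau$, and let $J$ be its Jacobian. Let $d(t)$ be the largest diameter of the sets $\tilde X(t,K_i\cup\supp\beta_i)$, so that $d(2\tau)\le Ch$. We work on the maximal interval on which
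\begin{equation}\label{boot}
\rho\le\rho^*,\qquad\int_0^t\|\Phi-\bar\Phi\|_\infty\le1,\qquad d(t)\le d_0 .
\end{equation}
In this step, $C$ does not depend on any of the small parameters.

Along particles, $q=\nu D_t\log(1+as)$. By \eqref{flux}, $C^{-1}\le J/(1+a\sigma_1)\le C$. Consequently
\begin{equation}\label{sig}
0\le\sigma\le C/a,\qquad 0\le q\le Ca'\sigma .
\end{equation}
A change of variables gives
\[
\|q\|_{10}^{10}\le C\frac{(a')^{10}}{a^9}\int\sigma_1\le C\theta,\qquad
\|\dot q\|_2^2\le C\Big(\frac{(a'')^2}{a}+\frac{(a')^4}{a^3}\Big)\int\sigma_1\le C\theta .
\]
We fix $\theta$ so that \eqref{Hq} holds.

The measures $\sigma$ and $\rho$ are sums of pieces with equal masses, and corresponding pieces lie within $d=d(t)$ of each other. Hence
\begin{equation}\label{couple}
\Big|\int(\sigma-\rho)\varphi\Big|\le Cd\,\|\nabla\varphi\|_\infty,\qquad \int_{B(x,r')}\sigma\le Cr'^3\quad\text{for }r'\ge d .
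\end{equation}
On the time support of $b$ we have $|\sigma-\rho|\le C/\theta$. The maps $L^\infty\to W^{-1,10}$ and $\nabla\Delta^{-1}:L^\infty\to C^0$ are compact. By the first part of \eqref{couple}, we can therefore fix $d_0<1/10$ so that \eqref{Hs} holds.

Proposition \ref{stab} now improves the second bound in \eqref{boot}. Since $p,q\ge0$, estimate \eqref{dens} persists, and this improves the first bound.

For the third one, note that $\curl u$ and $\dv u-q/\nu$ are bounded by $C$ in $L^1(2\tau,t;L^\infty)$. This follows from \eqref{ell}, \eqref{flux}, \eqref{Hs} and Proposition \ref{stab}. So $u-\nu^{-1}\nabla\Delta^{-1}q$ is log-Lipschitz, with a constant whose time integral is at most $C$. If $|x-x'|\le d$, then \eqref{sig} and \eqref{couple} give
\begin{align*}
|\nabla\Delta^{-1}q(x)-\nabla\Delta^{-1}q(x')|
&\le Ca'\Big(\|\sigma\|_\infty^{2/3}\Big(\int_{B(x,2d)}\sigma\Big)^{1/3}+d\int_{|z-x|>2d}\frac{\sigma(z)\,dz}{|z-x|^3}\Big)\\
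&\le Ca'\big(a^{-2/3}d+d|\log d|\big)\le Cd|\log d| .
\end{align*}
Thus $d(t)\le Ch+\int_{2\tau}^tk\,d\,|\log d|$ with $\|k\|_{L^1}\le C$. Osgood's lemma yields $d\le d_0/2$ if $h$ is small. By Lemma \ref{cont}, the solution exists on $[0,T]$.

We call it $(\rho_\eps,u_\eps)$. It solves \eqref{NS} with the force $g_\eps+f_\eps$, where $f_\eps=\sigma b-\nabla q-Lv$ vanishes for $t\notin[\tau,2T/3]$. It satisfies
\begin{equation}\label{ideal}
\rho_\eps\le\rho^*/4,\qquad \|\rho_\eps-\bar\rho\|_{L^\infty L^2}+\|u_\eps-u_*\|_{L^2(3T/4,T;H^1)}\le\eta .
\end{equation}
After time $2\tau$ the anchor stays within $C(\eta+h)$ of $\bar X(t,x_0)$. For $\eta$ and $h$ small, it thus lies in $B(x_0,2r)$ at all times.

\medskip\noindent
{\sc Step 4. Transfer of the force to $\omega$.}
All parameters except $\eps$ are now frozen. By Lemma \ref{cont} and the transport equations, $\cN(\rho_\eps,u_\eps)$ and $\|f_\eps\|_{\cF}$ are bounded. Along a subsequence, the flows and their inverses converge uniformly on $[0,T]$, and $f_\eps\to f^0$ in $L^2H^{-1}$, with $\|f^0\|_{\cF}<\infty$. Each set $G^0(t)$ is open and connected, and it meets $\omega$ because of the anchor. By Claim 1 and the choice of the $\beta_i$, the force $f^0$ is compactly supported in the open set
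\[
\mathcal G=\{(t,x):\ 0<t<3T/4,\ x\in G^0(t)\}.
\]
We can therefore find finitely many open intervals $I_j$, covering the time support of $f^0$, and connected open sets $O_j$ meeting $\omega$, such that $\overline{I_j\times O_j}\subset\mathcal G$ and the sets $I_j\times O_j$ cover $\supp f^0$. We fix them once and for all.

Mollify $f^0$ and use a partition of unity. Approximate each piece in $C^1_tL^4_x$ by finite sums of products of functions in $C_c^\infty(I_j)$ and $C_c^\infty(O_j)$, and apply Lemma \ref{runge} to the second factors. This yields fields $W\in C_c^\infty(\bigcup_jI_j\times O_j)$ and $f_\omega\in C_c^\infty((0,T)\times\omega)$ such that $f^1=LW+f_\omega$ is as close to $f^0$ in $L^2H^{-1}$ as we wish, while $\|f^1\|_{\cF}\le\|f^0\|_{\cF}+1$.

Apply Corollary \ref{cor} with the reference $(\rho_\eps,u_\eps)$ and the force $g_\eps+f^1$. Given $\eta'\in(0,\eta)$, we can fix $W$ and $f_\omega$ so that, for all small $\eps$, the corresponding solution $(\rho^1,u^1)$ exists on $[0,T]$ and is $\eta'$-close to $(\rho_\eps,u_\eps)$. Moreover $\cN(\rho^1,u^1)$ is bounded. If $\eta'$ is small, the backward flow of $u^1$ maps the sets $\overline{I_j\times O_j}$ into $G_0$. On these sets $\rho^1=\eps\hat\rho$, where $\hat\rho$ solves the continuity equation with velocity $u^1$ and datum $\rho^\flat(0)$. The function $\hat\rho$ is bounded in $L^\infty W^{1,4}$.

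It follows that $(\rho^1,u^1+W)$ satisfies the equations in \eqref{ref} with $b=0$, with the force $g_\eps+f_\omega$, and with the residuals
\[
r_1=\dv(\rho^1W),\qquad r_2=\rho^1\big(W_t+u^1\cdot\nabla W+W\cdot\nabla(u^1+W)\big).
\]
Both are $O(\eps)$ in $L^2L^2$. Since $W$ is fixed, Corollary \ref{cor} applies again for small $\eps$. It gives a smooth solution $(\rho,u)$ of \eqref{NS} on $[0,T]$, which is $\eta$-close to $(\rho^1,u^1+W)$. Its force $g_\eps+f_\omega$ is supported in $\omega$.

For $t\ge3T/4$ we have $W=0$, and $\bar\rho=1$ outside $\omega_0$. By \eqref{ideal}, at some time $t_1\in(3T/4,T)$,
\[
\rho\le\rho^*,\qquad \|\rho-1\|_{L^2(\T^3\setminus\omega_0)}+\|u-u_*\|_{H^1}\le C\eta ,
\]
with $C$ independent of $\eta$. It remains to fill the hole. Let $\zeta\in C_c^\infty(B(x_0,2r);[0,1])$ equal $1$ on $\omega_0$, and let $m_1=\int\zeta\rho(t_1)/\int\zeta$. Conservation of mass gives $|m_1-1|\le C\eta$. By Lemma \ref{surgery}, we may replace $\rho(t_1)$ by $(1-\zeta)\rho(t_1)+m_1\zeta$ without changing $u(t_1)$. As $\eta$ is arbitrary, Theorem \ref{approx} is proved. \qed

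\section{Exact controllability and exponential stability}\label{sec4}

The notation introduced in Section \ref{sec3} is no longer in force.

\subsection{Local exact controllability}

\begin{theorem}\label{local}
There exist $u_*\in\R^3$ and $\delta_*>0$ such that the conclusion of Theorem \ref{main} holds for all data with mean density $1$ and $\|(\rho_0-1,u_0-u_*)\|_{H^2}\le\delta_*$.
\end{theorem}

\begin{proof}
The flow will stay close to the current $(1,u_*)$ on an interval $[-T_0,0]$, and will be stopped on $[0,T]$.

\medskip\noindent
{\sc Step 1. Lagrangian coordinates.}
Let $H^2_\circ$ be the space of $H^2$ functions with mean zero, and set
\[
H=H^2_\circ\times H^2,\qquad V=H^2_\circ\times H^3,\qquad V'=H^2_\circ\times H^1 ,
\]
the second components being vector fields. If $\xi$ is small in $H^3$, then $X=\mathrm{id}+\xi$ is an $H^3$ diffeomorphism. Composition with $X^{\pm1}$ is bounded on $H^j$ for $j\le3$, and depends on $\xi$ in a strongly continuous way \cite{IKT}. We look for solutions in the form
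\[
\rho\circ X=\frac1{1-a},\qquad u\circ X=v=\xi_t,\qquad f\circ X=\frac g{1-a},\qquad a=1-\det\nabla X .
\]
Then $a_t=-\operatorname{tr}(\operatorname{adj}(\nabla X)\nabla v)$, which has mean zero by Piola's identity. For $U=(a,v)$, system \eqref{NS} becomes
\begin{equation}\label{lag}
U_t=AU+\cB(a,\nabla\xi)U+(0,g),\qquad AU=(-\dv v,\ Lv-\nu\kappa\nabla a),\qquad \kappa=p'(1)/\nu .
\end{equation}
Recall that $H^2$ is an algebra and that $H^2\cdot H^1\subset H^1$. Hence $(a,\nabla\xi)\mapsto\cB$ is Lipschitz from a small ball in $H^2$ to $\mathcal L(V,V')$, with $\cB(0)=0$. Both $A$ and $\cB$ vanish on constant velocities. Conversely, \eqref{lag} and $\xi_t=v$ imply that $a+\det\nabla X$ is independent of time. So a solution of \eqref{lag} gives a solution of \eqref{NS} as soon as this quantity equals $1$ at one instant.

We first study the linear system
\begin{equation}\label{lin}
U_t=AU+F+(0,g).
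\end{equation}
Controls are measured in $L^2H^1$. For a weight $w(t)$ we set $\|U\|_w=\|wU\|_{L^\infty H}+\|wU\|_{L^2V}$.

\medskip\noindent
{\sc Step 2. The spectrum.}
We separate parabolic and slow modes, as in \cite{LZ,BKL}. At a frequency $k\ne0$, the part of $\hat v_k$ orthogonal to $k$ decays at the rate $\mu|k|^2$. The pair $(\hat a_k,ik\cdot\hat v_k/|k|)$ has the decay rates $\lambda_\pm(|k|)$, which solve $\lambda^2-\nu|k|^2\lambda+\nu\kappa|k|^2=0$. For large $|k|$ we have $\lambda_+\ge\nu|k|^2/2$, whereas
\[
\lambda_-(|k|)=2\kappa\Big/\Big(1+\sqrt{1-4\kappa/(\nu|k|^2)}\Big)
\]
\emph{decreases strictly} to $\kappa$. The slow and fast eigenvectors are $(1,\lambda_-/|k|)$ and $(|k|/\lambda_+,1)$.

Fix $K_0\ge1$ such that, for $|k|>K_0$, we have $\kappa<\lambda_-\le5\kappa/4$ and the other rates exceed $\max(2\kappa,c|k|^2)$. For $K\ge K_0$, let $\Pi_K$ be the spectral projection on the slow modes with $|k|>K$, and let $\Pi=\Pi_{K_0}$. The form of the eigenvectors shows the following.
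\begin{itemize}
\item The $\Pi_K$ are uniformly bounded from $V'$ to $V$, and tend strongly to $0$.
\item $\|v\|_{H^3}\le C\|a\|_{H^2}$ for $(a,v)\in\Pi H$.
\item On bounded intervals, \eqref{lin} is well posed in $CH\cap L^2V$, for data in $H$ and sources in $L^2V'$. The same is true with one more derivative.
\end{itemize}

\medskip\noindent
{\sc Step 3. Controls with a fixed support.}
In this step the controls are supported in $\omega_0$ and depend linearly on the data. Let $P_N$ be the projection on the frequencies $|k|\le N$.

\smallskip\noindent
{\sc Claim 4.} \emph{Let $N\ge1$, $0<\tau\le1$ and $F=0$. One can achieve $P_NU(\tau)=0$ with $\|g\|\le C\tau^{-2}e^{CN}\|P_NU(0)\|_H$.}

Let $(a,v)=e^{tA}P_NU(0)$. Let $\phi(t)$ be a cutoff at scale $\tau$, equal to $1$ near $0$ and to $0$ near $\tau$. Then $(\phi a,\phi v-\phi'\nabla\Delta^{-1}a)$ solves \eqref{lin} with a force $g_0=P_Ng_0$ of norm at most $C\tau^{-2}\|P_NU(0)\|_H$. Take a nonzero $\chi\in C_c^\infty(\omega_0)$ with $\chi\ge0$. The spectral inequality \cite{JL} states that $\|\varphi\|_2^2\le Ce^{CN}\int\chi\varphi^2$ if $\varphi=P_N\varphi$. So $g=\chi(P_N\chi P_N)^{-1}g_0$ has the required size, and $P_Ng=g_0$.

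\smallskip\noindent
{\sc Claim 5.} \emph{Let $K\ge K_0$. There is $M>0$ such that, with $m(t)=\exp(Mt/(1-t))$, every $U(0)\in H$ and $F$ admit a control on $[0,1]$ for which}
\[
\|(I-\Pi_K)U\|_m+\|mg\|\le C_K\big(\|(I-\Pi_K)U(0)\|_H+\|m^2F\|_{L^2V'}\big).
\]

First let $F=0$, and follow \cite{LR}. Divide $[0,\tau]$ into consecutive intervals of lengths $2\tau_j$, where $\tau_j=2^{-j-2}\tau$ and $j\ge0$. Let $n_j$ be the norm of $(I-\Pi_K)U$ at the start of the $j$th interval. On its first half, apply Claim 4 to this projected state with $N=D/\tau_j$, where $D\ge K$. On its second half take $g=0$. The projected state then contains only parabolic modes with $|k|>N$. Thus
\[
\|g_j\|\le e^{C_1D/\tau_j}n_j,\qquad n_{j+1}\le e^{(C_1D-cD^2)/\tau_j}n_j ,
\]
with $C_1$ independent of $D$. If $cD\ge4C_1$, we obtain $(I-\Pi_K)U(\tau)=0$ with $\|g\|\le e^{M_0/\tau}n_0$, for some $M_0=M_0(K)$.

For a general $F$ we follow \cite{LTT}. Let $t_j=1-(3/4)^j$. On $[t_j,t_{j+1}]$, use the control just constructed for the state $(I-\Pi_K)U(t_j)$. Only the source then contributes to $(I-\Pi_K)U(t_{j+1})$, whose norm is at most $Cm(t_j)^{-2}\|m^2F\|_{L^2V'}$. The weighted norms on $[t_{j+1},t_{j+2}]$ are therefore at most
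\[
C_K\exp\Big(\big(\tfrac{16}3M_0-2M+\tfrac{16}9M\big)(4/3)^j\Big)\|m^2F\|_{L^2V'} .
\]
This is summable for $M=30M_0$, and Claim 5 follows.

\smallskip
Next we solve \eqref{lin} on $[0,\infty)$. Let $\alpha=3\kappa/4$, $U(0)=U_0$ and $e^{2\alpha t}F\in L^2V'$. On each interval $[j,j+1]$, apply the control of Claim 4 with $N=K_0$ to the state $U(j)$. Then $P_{K_0}U(j+1)$ depends only on $F|_{[j,j+1]}$. So $g$ and $P_{K_0}U$ admit the weight $e^{2\alpha t}$. The parabolic modes admit it too, since $2\alpha<2\kappa$. With $G=F+(0,g)$, the slow modes are given by
\[
\Pi U(t)=e^{tA}z-\int_t^\infty e^{(t-t')A}\Pi G\,dt',\qquad z=\Pi U_0+\int_0^\infty e^{-t'A}\Pi G\,dt' .
\]
These integrals converge because $2\alpha>5\kappa/4$. We have thus defined a linear map $R_\infty(U_0,F)=e^{tA}z+U^\sharp$, with
\begin{equation}\label{Rinf}
\|z\|_H+\|U^\sharp\|_{e^{2\alpha t}}\le C\big(\|U_0\|_H+\|e^{2\alpha t}F\|_{L^2V'}\big),\qquad\|e^{tA}z\|_V\le Ce^{-\kappa t}\|z\|_H .
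\end{equation}

\smallskip\noindent
{\sc Claim 6.} \emph{For each integer $K>K_0$ there is $T=T_K\ge K$ with the following property. Let $w=e^{\alpha t}$ on $[0,T-1]$ and $w=e^{\alpha t}m(t-T+1)$ on $[T-1,T)$. There is a linear map $R_K:(U_0,F)\mapsto U$, with values in the controlled solutions of \eqref{lin} on $[0,T]$, such that $U(T)=0$, $U(0)-U_0\in\Pi_KH$, and}
\[
\big\|U-\mathbf 1_{[0,T-1]}\big(R_\infty(U_0,F)-e^{tA}\Pi_Kz\big)\big\|_w\le\mathfrak n/K,\qquad\mathfrak n=\|U_0\|_H+\|w^2F\|_{L^2V'} .
\]

Here $F$ is extended by zero. Let $\gamma=\lambda_-(K)$ and $\gamma'=\lambda_-(\sqrt{K^2+1})$, so that $\alpha<\gamma'<\gamma<2\alpha$. We solve for $(I-\Pi_K)U$ forward from $(I-\Pi_K)U_0$, and for $\Pi_KU$ backward from $\Pi_KU(T)=0$. On $[0,T-1]$ we use the control of $R_\infty$. By \eqref{Rinf}, $\|(I-\Pi_K)U(T-1)\|_H\le Ce^{-\gamma T}\mathfrak n$. On $[T-1,T]$ we use Claim 5. As $m$ is increasing, the backward solution $\Pi_KU$ obeys the same weighted bound. So the $w$-norm of $U$ on $[T-1,T]$ is at most $C_Ke^{(\alpha-\gamma)T}\mathfrak n$. On $[0,T-1]$, the difference to be estimated equals
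\[
e^{(t-T+1)A}\,\Pi_K(U-U^\sharp)(T-1),
\]
and its norm in $V$ is at most $C_Ke^{-\gamma't}e^{-(\gamma-\gamma')T}\mathfrak n$. The claim follows for $T$ large. In particular, $\|R_K(U_0,F)\|_w\le C\mathfrak n$ with $C$ independent of $K$.

\medskip\noindent
{\sc Step 4. A current that decays.}
For $U=(a,v)$ on $[0,T]$, let $\xi^+(t)=-\int_t^Tv$ and $N^+(U)=\cB(a,\nabla\xi^+)U$. We allow $T=\infty$, with $w=e^{\alpha t}$. Since $e^{-\alpha t}w$ is nondecreasing, $\|w\xi^+\|_{L^\infty H^3}\le C\|U\|_w$. Hence, for small $U_1,U_2$ and uniformly in $K$,
\begin{equation}\label{quad}
\|w^2(N^+(U_1)-N^+(U_2))\|_{L^2V'}\le C(\|U_1\|_w+\|U_2\|_w)\|U_1-U_2\|_w .
\end{equation}
Fix a vector $u_*$ with rationally independent components. We take it small in terms of $r$ and of the constants in \eqref{Rinf}, \eqref{quad} and the bound for $R_K$. Let $E=(0,u_*)$. The contraction principle gives $\bar U=R_\infty(E,N^+(\bar U))$, with $\|\bar U\|_{e^{\alpha t}}\le C|u_*|$. Let $\bar\xi$ be its displacement, and let $\Theta=\mathrm{id}+\bar\xi(0)$. The conserved quantity $\bar a+\det(I+\nabla\bar\xi)$ tends to $1$ as $t\to\infty$, and $\bar a(0)=0$. So $\Theta$ preserves volume, and composition with $\Theta^{\pm1}$ is bounded on $H$.

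Let $\bar U_K=\mathbf 1_{[0,T_K-1]}\bar U$. By \eqref{Rinf}, $\|\bar U_K-\bar U\|_{e^{\alpha t}}\to0$. By \eqref{quad}, the vectors $z_K$ associated with $(E,N^+(\bar U_K))$ converge in $H$, so that $\Pi_Kz_K\to0$. Claim 6 now gives
\begin{equation}\label{res}
\|R_K(E,N^+(\bar U_K))-\bar U_K\|_w\to0\qquad\text{as }K\to\infty .
\end{equation}

\medskip\noindent
{\sc Step 5. Controls with a moving support.}
By Kronecker's theorem, finitely many balls $B(x_0-t_ju_*,r)$ with $t_j<-1$ cover $\T^3$. Let $(\chi_j)$ be a subordinate partition of unity, and let $T_0>\max|t_j|$. Let $\phi_j$ increase smoothly from $0$ to $1$ on $[t_j,t_j+1]$. Given $b\in H^2_\circ$, solve
\[
a_t+\kappa a=\psi-\text{mean}(\psi),\quad a(-T_0)=0,\qquad v=-\nabla\Delta^{-1}a_t,\qquad\psi=e^{-\kappa t}\sum_j\phi_j'\chi_jb .
\]
This is the counterpart of the transport-elliptic splitting of \cite{RZ}. We have $a(0)=b$, and $(a,v)$ solves \eqref{lin} with $F=(0,v_t)$ and $g=\nu\nabla\psi$. The control $g(t)$ is supported in $B(x_0-tu_*,2r)$. Both $v$ and $v_t$ are bounded in $C([-T_0,0];H^3)$ by $C\|b\|_{H^2}$. So the solution of \eqref{lin} with this $g$, with $F=0$ and with zero data at $-T_0$, differs at $t=0$ from $(b,0)$ by a term bounded in $H^3\times H^3$.

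For $\zeta=(\zeta_1,\zeta_2)\in\Pi H$, let $S\zeta$ be this solution for $b=\zeta_1\circ\Theta^{-1}$. By Step 2,
\[
(S\zeta)(0)\circ\Theta=\zeta+\cK\zeta,\qquad\text{with }\cK:\Pi H\to H\text{ compact}.
\]
Bounded sequences $\zeta_K\in\Pi_KH$ tend weakly to $0$. Hence the norm of $\cK$ on $\Pi_KH$ tends to $0$ as $K\to\infty$.

\medskip\noindent
{\sc Step 6. The fixed point.}
The unknowns are $U^-$ on $[-T_0,0]$, $U^+$ on $[0,T_K]$, and $\zeta\in\Pi_KH$. We give the triple the norm
\[
\max\big(\|U^-\|_{L^\infty H\cap L^2V}/(1+\|S\|),\ \|U^+\|_w,\ \|\zeta\|_H\big).
\]
For $t\le0$ we relabel the particles by $\Theta$. The state is then $E+U^-$, and the flow is $X^-=\mathrm{id}+tu_*+\xi^-$, where
\[
\xi^-(t)=(\xi^+(0)-\bar\xi(0))\circ\Theta^{-1}-\int_t^0v^- .
\]
Thus $X^-(0)\circ\Theta=\mathrm{id}+\xi^+(0)$. Given $W\in H$, solve
\[
Z_t=AZ+\cB(a^-,\nabla\xi^-)U^-,\qquad Z(-T_0)=W,
\]
and put $U_0=E+Z(0)\circ\Theta+\cK\zeta$. Define $\Gamma(U^-,U^+,\zeta)=(\tilde U^-,\tilde U^+,\tilde\zeta)$ by
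\[
\tilde U^+=R_K(U_0,N^+(U^+)),\qquad\tilde\zeta=\tilde U^+(0)-U_0,\qquad\tilde U^-=Z+S\tilde\zeta .
\]

Consider the closed ball of radius $\eta$ centered at $(0,\bar U_K,0)$. On it, $U^-$ and $\xi^-$ have size at most $C'(\eta+o(1))$. Here $C'$ may depend on $u_*$ and $T_0$, and $o(1)$ refers to $K\to\infty$. Hence $Z$ and $U_0$ are Lipschitz functions of the triple, with constant $C'(\eta+o(1))$. By \eqref{quad}, the Lipschitz constant of $\Gamma$ is at most
\[
C|u_*|+C'(\eta+o(1)).
\]
The constant $C$ does not depend on $u_*$, and our choice in Step 4 ensures $C|u_*|\le1/4$. By \eqref{res} and $\bar U_K(0)=E$, the map $\Gamma$ moves the center by at most $C'\|W\|_H+o(1)$. We choose $\eta$ small, then $K$ large, then $\|W\|_H$ small. Then $\Gamma$ is a contraction of the ball, and its fixed point depends continuously on $W$.

At the fixed point,
\[
U^+(0)=U_0+\zeta=E+U^-(0)\circ\Theta .
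\]
So the two pieces match. At $t=T_K$ we have $U^+=0$ and $\xi^+=0$. As $\Theta$ preserves volume, $a+\det\nabla X=1$ throughout. We obtain a solution of \eqref{NS} in the class \eqref{class} that ends at rest. Its force is supported in $\omega$, since $|\xi^\pm|\le r$.

\medskip\noindent
{\sc Step 7. The initial data.}
Let $\mathcal O$ be a small closed ball of $H^3$ centered at $0$, with the topology of $H^2$. It is compact and convex. For $\xi\in\mathcal O$, let $X_\xi=\mathrm{id}-T_0u_*+\xi$ and
\[
W(\xi)=\big(1-1/(\rho_0\circ X_\xi)-m_\xi,\ u_0\circ X_\xi-u_*\big),
\]
where the constant $m_\xi$ makes the first component mean free. Then $\|W(\xi)\|_H\le C\delta_*$. The map $W:\mathcal O\to H$ is continuous. This is clear for smooth data, and it follows in general because the composition operators are uniformly bounded on $H^2$.

If $\eta$, $1/K$ and $\delta_*$ are small, then $\xi\mapsto\xi^-(-T_0)$, computed with $W=W(\xi)$, maps $\mathcal O$ continuously into itself. By Schauder's theorem it has a fixed point. There $X^-(-T_0)=X_\xi$, so that $\det\nabla X_\xi=1/(\rho_0\circ X_\xi)+m_\xi$. Multiplying by $\rho_0\circ X_\xi$ and integrating, we find $m_\xi=0$, because $\rho_0$ has mean $1$. Thus the solution starts from $(\rho_0,u_0)$.
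\end{proof}

\subsection{Exponential stability}
The states given by Theorem \ref{approx} are far from constant in $H^2$, and their density is very small in places. The free evolution removes both defects. The proof adapts to the torus the small energy theory of Hoff \cite{Hoff} and of Huang, Li and Xin \cite{HLX}; see also \cite{WZ} for the decay in $L^2$ and $L^\infty$.

\begin{proposition}\label{decay}
For each $\rho^*\ge1$ there is $\eta>0$ with the following property. Let $u_*\in\R^3$, and let $(\rho_1,u_1)$ be smooth, with $0<\rho_1\le\rho^*$ and $\|\rho_1-1\|_2+\|u_1-u_*\|_{H^1}\le\eta$. Then the smooth solution of \eqref{NS} with $f=0$ and data $(\rho_1,u_1)$ is global. It converges exponentially in $H^2$ to $(1,u_\infty)$, where $u_\infty$ is the mean value of $\rho_1u_1$.
\end{proposition}

\begin{proof}
By Galilean invariance we may assume that $\int\rho u=0$ and $\|u_1\|_{H^1}\le C\eta$. We work on the maximal interval on which $\rho\le2\rho^*$. The constant $c>0$ may decrease from line to line. Let $\pi=p(\rho)-p(1)$ and $Y=\int\rho|\dot u|^2$.

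\smallskip\noindent
{\sc Step 1. Global existence.}
The energy
\[
\cE=\int\Big(\tfrac12\rho|u|^2+\rho\int_1^\rho\frac{p(s)-p(1)}{s^2}\,ds\Big)
\]
is comparable to $\int\rho|u|^2+\|\rho-1\|_2^2$, and $\cE'\le-c\|u\|_{H^1}^2$. The functional $I=-\int\rho u\cdot\nabla\Delta^{-1}(\rho-1)$ satisfies $|I|\le C\cE$ and $I'\le-c\|\rho-1\|_2^2+C\|u\|_{H^1}^2$. Adding a small multiple of $I$ to $\cE$, we get
\[
\sup_te^{ct}\cE+\int e^{ct}\|u\|_{H^1}^2\,dt\le C\eta^2 .
\]
For large $C_2$, the quantity $\mathcal H=-\frac12\int Lu\cdot u-\int\pi\dv u+C_2\cE$ is comparable to $\|\nabla u\|_2^2+\cE$. Multiplying the momentum equation by $\dot u$ gives $\mathcal H'+Y\le C(\|\nabla u\|_3^3+\|\nabla u\|_2^2)$. Moreover $\|\nabla u\|_6\le C(1+Y^{1/2})$. So, as long as $\mathcal H\le1$,
\[
\mathcal H'+\mathcal H+Y/2\le C(\|\nabla u\|_2^{3/2}+\cE).
\]
For small $\eta$ we conclude that $\sup_te^{ct}\mathcal H+\int e^{ct}Y\,dt\le C\eta$. Next, \eqref{hoff} gives
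\[
Y'+c\|\dot u\|_{H^1}^2\le C(Y+\|\nabla u\|_2)+C\|\nabla u\|_2Y^{3/2}.
\]
We multiply by $te^{ct}$ and apply Gronwall's lemma, using $\int\|\nabla u\|_2Y^{1/2}dt\le C$. This yields
\[
\sup_tte^{ct}Y+\int te^{ct}\|\dot u\|_{H^1}^2\,dt\le C\eta .
\]
Let $\Phi=\nu\dv u-\pi$ and $k=\|\Phi\|_{W^{1,4}}+\|\curl u\|_{W^{1,4}}$. By \eqref{ell}, $k\le C(Y^{1/8}\|\dot u\|_{H^1}^{3/4}+\cE^{1/2})$. As $t^{-4/5}$ is integrable near $0$, H\"older's inequality gives $\int e^{ct}k\,dt\le C\eta^{1/2}$. Now
\begin{equation}\label{ode}
\nu D_t\log\rho+p(\rho)-p(1)=-\Phi ,
\end{equation}
and $p$ is increasing. So $\rho\le\rho^*\exp(C\eta^{1/2})<2\rho^*$. By Lemma \ref{cont}, the solution is global.

\smallskip\noindent
{\sc Step 2. Convergence in $H^2$.}
The constants may now depend on the solution. By \eqref{ode}, $\rho$ is bounded below, and then $\|\log\rho\|_\infty\le Ce^{-ct}$. Let $y_1=\|\nabla\log\rho\|_4$ and $y_2=\|\nabla^2\log\rho\|_2$. Differentiating \eqref{ode} and using \eqref{log}, we obtain
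\[
y_1'+cy_1\le Ck+C\|\nabla u\|_\infty y_1,\qquad\|\nabla u\|_\infty\le Ck+Ce^{-ct}\log(2+y_1).
\]
Gronwall's lemma bounds $\log(2+y_1)$. Hence $\nabla u\in L^1(0,\infty;L^\infty)$ and $y_1\le Ce^{-ct}$. By \eqref{ell}, $\|\nabla^2u\|_4\le C(k+y_1)$ and $\|\nabla^2\Phi\|_2\le C\|\dot u\|_{H^1}$. Differentiating \eqref{ode} again gives
\[
y_2'+cy_2\le C\big(\|\nabla u\|_\infty y_2+(k+y_1)y_1+\|\dot u\|_{H^1}\big),
\]
so that $y_2\le Ce^{-ct}$. Finally $\|u\|_{H^2}\le C(Y^{1/2}+y_1)\le Ce^{-ct}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $u_*$ and $\delta_*$ from Theorem \ref{local}, and then $\rho^*\ge1$ from Theorem \ref{approx}. Choose $\eta$ as in Proposition \ref{decay}. Since $|u_\infty-u_*|\le C\rho^*\eta$, we may also require $\|u_\infty-u_*\|_{H^2}\le\delta_*/2$. We apply the control of Theorem \ref{approx} and then switch it off. By Proposition \ref{decay}, after a finite time the state is within $\delta_*$ of $(1,u_*)$ in $H^2$. Theorem \ref{local} then brings it exactly to rest. Uniqueness was observed after Proposition \ref{stab}.
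\end{proof}

\begin{thebibliography}{99}
\bibitem{BKM} J. T. Beale, T. Kato, A. Majda, {\em Remarks on the breakdown of smooth solutions for the 3-D Euler equations}, Comm. Math. Phys. {\bf 94} (1984), 61--66.
\bibitem{BKL} K. Beauchard, A. Koenig, K. Le Balc'h, {\em Null-controllability of linear parabolic-transport systems}, J. \'Ec. polytech. Math. {\bf 7} (2020), 743--802.
\bibitem{CRZ} F. W. Chaves-Silva, L. Rosier, E. Zuazua, {\em Null controllability of a system of viscoelasticity with a moving control}, J. Math. Pures Appl. {\bf 101} (2014), 198--222.
\bibitem{CRR} S. Chowdhury, M. Ramaswamy, J.-P. Raymond, {\em Controllability and stabilizability of the linearized compressible Navier--Stokes system in one dimension}, SIAM J. Control Optim. {\bf 50} (2012), 2959--2987.
\bibitem{Coron} J.-M. Coron, {\em Control and Nonlinearity}, Amer. Math. Soc., 2007.
\bibitem{CF} J.-M. Coron, A. V. Fursikov, {\em Global exact controllability of the 2D Navier--Stokes equations on a manifold without boundary}, Russian J. Math. Phys. {\bf 4} (1996), 429--448.
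\bibitem{EGG} S. Ervedoza, O. Glass, S. Guerrero, {\em Local exact controllability for the two- and three-dimensional compressible Navier--Stokes equations}, Comm. Partial Differential Equations {\bf 41} (2016), 1660--1691.
\bibitem{EGGP} S. Ervedoza, O. Glass, S. Guerrero, J.-P. Puel, {\em Local exact controllability for the one-dimensional compressible Navier--Stokes equation}, Arch. Ration. Mech. Anal. {\bf 206} (2012), 189--238.
\bibitem{ES} S. Ervedoza, M. Savel, {\em Local boundary controllability to trajectories for the 1D compressible Navier--Stokes equations}, ESAIM Control Optim. Calc. Var. {\bf 24} (2018), 211--235.
\bibitem{FI} A. V. Fursikov, O. Yu. Imanuvilov, {\em Exact controllability of the Navier--Stokes and Boussinesq equations}, Russian Math. Surveys {\bf 54} (1999), 565--618.
\bibitem{Hoff} D. Hoff, {\em Global solutions of the Navier--Stokes equations for multidimensional compressible flow with discontinuous initial data}, J. Differential Equations {\bf 120} (1995), 215--254.
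\bibitem{HLX} X. Huang, J. Li, Z. Xin, {\em Global well-posedness of classical solutions with large oscillations and vacuum to the three-dimensional isentropic compressible Navier--Stokes equations}, Comm. Pure Appl. Math. {\bf 65} (2012), 549--585.
\bibitem{IKT} H. Inci, T. Kappeler, P. Topalov, {\em On the regularity of the composition of diffeomorphisms}, Mem. Amer. Math. Soc. {\bf 226} (2013), no. 1062.
\bibitem{JL} D. Jerison, G. Lebeau, {\em Nodal sets of sums of eigenfunctions}, in Harmonic Analysis and Partial Differential Equations, Univ. Chicago Press, 1999, 223--239.
\bibitem{KSV} K. Koike, F. Sueur, G. Vergara-Hermosilla, {\em Local exact Lagrangian controllability for 1D barotropic compressible Navier--Stokes equations}, arXiv:2407.19210.
\bibitem{Lax} P. D. Lax, {\em A stability theorem for solutions of abstract differential equations, and its application to the study of the local behavior of solutions of elliptic equations}, Comm. Pure Appl. Math. {\bf 9} (1956), 747--766.
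\bibitem{LR} G. Lebeau, L. Robbiano, {\em Contr\^ole exact de l'\'equation de la chaleur}, Comm. Partial Differential Equations {\bf 20} (1995), 335--356.
\bibitem{LZ} G. Lebeau, E. Zuazua, {\em Null-controllability of a system of linear thermoelasticity}, Arch. Rational Mech. Anal. {\bf 141} (1998), 297--329.
\bibitem{LTT} Y. Liu, T. Takahashi, M. Tucsnak, {\em Single input controllability of a simplified fluid-structure interaction model}, ESAIM Control Optim. Calc. Var. {\bf 19} (2013), 20--42.
\bibitem{Maity} D. Maity, {\em Some controllability results for linearized compressible Navier--Stokes system}, ESAIM Control Optim. Calc. Var. {\bf 21} (2015), 1002--1028.
\bibitem{MRR} P. Martin, L. Rosier, P. Rouchon, {\em Null controllability of the structurally damped wave equation with moving control}, SIAM J. Control Optim. {\bf 51} (2013), 660--684.
\bibitem{Molina} N. Molina, {\em Local exact boundary controllability for the compressible Navier--Stokes equations}, SIAM J. Control Optim. {\bf 57} (2019), 2152--2184.
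\bibitem{RZ} L. Rosier, B.-Y. Zhang, {\em Unique continuation property and control for the Benjamin--Bona--Mahony equation on the torus}, arXiv preprint (2012); published in J. Differential Equations {\bf 254} (2013), 141--178.
\bibitem{SWZ} Y. Sun, C. Wang, Z. Zhang, {\em A Beale--Kato--Majda blow-up criterion for the 3-D compressible Navier--Stokes equations}, J. Math. Pures Appl. {\bf 95} (2011), 36--47.
\bibitem{Tao} Q. Tao, {\em Local exact boundary controllability for the full compressible magnetohydrodynamic equations}, arXiv:2611.11105.
\bibitem{VH} A. I. Vol'pert, S. I. Hudjaev, {\em On the Cauchy problem for composite systems of nonlinear differential equations}, Math. USSR-Sb. {\bf 16} (1972), 517--544.
\bibitem{WZ} G. Wu, X. Zhong, {\em Global stability and nonvanishing vacuum states of 3D compressible Navier--Stokes equations}, SIAM J. Math. Anal. {\bf 55} (2023).
\end{thebibliography}

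\end{document}
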